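# Sparse Regression on Random Supports Using Anchored Signal Space Pursuit

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many samples does a polynomial-time algorithm need for $K$-sparse linear regression with $n$ covariates, when the design is arbitrary and the support is random? For constant prediction error, exhaustive search needs order $K\log(n/K)$. The best published efficient algorithm uses order $(K^4+K^2\log n)(\log\log\kappa)^2$, where $\kappa$ is a sparse condition number. We show that the correct exponent of $K$ is one. Our algorithm, anchored signal space pursuit (ASSP), starts from random columns and repeatedly adds the block that brings the selected span closest to the observation. For every $\gamma>0$, it succeeds with $O_\gamma(K^{1+\gamma}\log n)$ samples, in time linear in the size of the design and polynomial in $K$. With time quasi-polynomial in $K$, $K(\log K)^{O(1)}\log n$ samples suffice. Both guarantees hold for every design, for most supports, and for arbitrary coefficients on those supports. They involve no condition number, the output is sparse, and the results extend to jointly sparse signals.

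## I. Introduction

Sparse linear models are a basic tool in statistics, signal processing, and learning theory. One observes
$$Y=AX+W, \tag{1}$$
where $A\in\mathbb R^{m\times n}$ is the design (sampling) matrix, $X\in\mathbb R^{n\times r}$ vanishes outside a set $S$ of $K$ rows, and $W$ is noise. The case $r=1$ is sparse linear regression. The prediction problem asks for an estimate $\widehat X$ such that $A\widehat X$ is close to $AX$. It is meaningful for every $A$, even when $X$ cannot be identified.

For $r=1$ and a constant signal-to-noise ratio, best subset selection reaches any constant error per sample with $m=O(K\log(n/K))$ [1], but it takes time $n^{O(K)}$. Guarantees for efficient methods are mainly of two types: 1) those that depend on the conditioning of sparse submatrices of $A$ [2]–[5], and 2) those that exploit structure such as a few outlying eigenvalues [6], [7]. When the support may be chosen together with the design, the low-degree conjecture rules out polynomial-time algorithms using $K^{2-c}\log n$ samples, for any $c>0$ [7], [8].

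One can instead let the support be random. Candès and Plan [9] did so for incoherent designs and random signs. Chandrasekaran, Meka, and Stavropoulos [10] gave the first guarantee for arbitrary designs. On a $1-\delta$ fraction of the supports, they reach error $\epsilon$ at noise level $\sigma$ with
$$m=O\!\left(\frac{\sigma^2(\log\log\kappa)^2}{\epsilon^2}\Big(\frac{K^4}{\delta}+K^2\log n\Big)\right). \tag{2}$$
They also showed that their type of preconditioner must set aside $\Omega(K^2/\delta)$ columns for some designs. This leaves open whether a polynomial gap in $K$ between efficient and exhaustive methods persists on random supports.

We show that it does not. The starting point for our selection rule is the signal space matching pursuit (SSMP) of Kim, Wang, Nguyen, and Shim [11], which builds on the rank-aware pursuit of Davies and Eldar [12]. SSMP selects columns by a distance between subspaces. Its analysis replaces the residual by an orthonormal basis, so that a dimension count does the work of an assumption on the singular values of the *signal*. We keep the selection principle. Our analysis has a loosely similar whitening step, applied to the *design*. A dimension count then does the work of the restricted isometry property.

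Put $\Lambda=K/(\epsilon\delta)$. We obtain three results.

1) We introduce ASSP (Section II). It selects at most $s$ columns and has two parameter settings:
$$\text{(i)}\quad s\le c_\gamma\,\frac K\epsilon\,\Lambda^{\gamma},\qquad \text{time } mnr\,\Lambda^{c_\gamma},\quad\text{for any fixed }\gamma>0; \tag{3}$$
$$\text{(ii)}\quad s\le c\,\frac K\epsilon\,\log^{16}\Lambda,\qquad \text{time } mnr\,\exp(c\log^7\Lambda). \tag{4}$$

2) For every $A$, a $1-\delta$ fraction of the supports has the following property. For any $X$ on such a support, ASSP approximates $AX$ with relative squared error $2\epsilon$, with probability at least $1-\delta$ (Theorem 1 in Section III).

3) With noise, $m=O(\sigma^2s\log n/\epsilon)$ samples give prediction error $O(\epsilon)$ (Theorem 2 in Section IV). A corresponding bound holds out of sample for Gaussian designs with unknown covariance. At constant accuracy it matches the information-theoretic limit up to $K^\gamma$ or $(\log K)^{O(1)}$ (Theorem 3).

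The following notation is used throughout.

- $\Omega=\{1,\dots,n\}$, $K\le n/2$, and $\epsilon,\delta\in(0,1/2]$. The constant $c$ is absolute, and $c_\gamma$ depends only on $\gamma$. Time counts arithmetic operations.
- $\mathcal R(F)$, $F^\dagger$, and $\|F\|$ are the column space, pseudoinverse, and Frobenius norm of $F$. The Frobenius inner product is $\langle\cdot,\cdot\rangle$.
- For a set or tuple $J$ of indices, $\mathcal V_J$ is the span of the columns $a_j$, $j\in J$. The projections onto $\mathcal V_J$ and its orthogonal complement are $P_J$ and $P_J^\perp$.
- A *draw* is a uniform element of $\Omega$, independent of all other draws. For a random scalar $\xi$, $\|\xi\|_{L^2}=(\mathbb E\xi^2)^{1/2}$.
- $\operatorname{Sym}_pf$ is the average of $f(u_1,\dots,u_p)$ over all permutations of its arguments. A function of the first few arguments is also regarded as a function of all $p$.

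## II. The Proposed ASSP Algorithm

### A. Preliminaries

**Definition 1.** Positive integers $\ell,D,M,t,N_0,\dots,N_\ell$ and reals $b,\theta>1$ are *admissible* if $N_0=4K$, $N_i\ge bN_{i-1}$, and, with $N=N_\ell$ and $H=72\ell^2\theta/\epsilon$,
$$1+\frac1D+\frac1M\le b,\qquad b^t\ge H,\qquad (b-1)M\ge H,\qquad \theta^\ell\ge\frac{72N}{\epsilon\delta}. \tag{5}$$

Given admissible parameters, define
$$L=t(D+1),\qquad \lambda^{-2}=H(2L+1)^2N(D+1),\qquad k_{\max}=\lceil4\lambda^{-2}\rceil,$$
$$\rho=\Big\lceil \frac{H\theta^\ell}{\delta}(2N+1)^{2t}\big(N(D+1)\big)^L\Big\rceil,\qquad g=\Big\lceil\log_2\frac1\delta\Big\rceil,\qquad s=gMN+(L^2+1)k_{\max}.$$
None of these numbers depends on $A$, $m$, $n$, or $r$.

### B. Algorithm Description

ASSP uses two random collections of columns. The *anchors* all enter the estimate. The *reservoir* is much larger, but its columns enter only when selected.

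> **Algorithm 1 (ASSP).** Input: $A$, $Y$, and admissible parameters.
>
> 1. Let the anchor set $T$ consist of $gMN$ draws. Put $S^0=T$.
> 2. Form a reservoir of $g\rho$ sets, each consisting of $L$ draws. Let $\mathcal J$ be the family of all sets $\{j\}\cup\Gamma_1\cup\dots\cup\Gamma_L$, where $j\in\Omega$ and the $\Gamma_i$ are reservoir sets, with repetition allowed.
> 3. For $k=1,\dots,k_{\max}$, choose $J\in\mathcal J$ minimizing $\|P^\perp_{S^{k-1}\cup J}Y\|$, and put $S^k=S^{k-1}\cup J$.
> 4. Output $\widehat S=S^{k_{\max}}$ and a least squares estimate $\widehat X$ supported on $\widehat S$.

For $r=1$, Step 3 is the subspace distance criterion of [11], evaluated on blocks. For any $r$, if $Y$ has orthonormal columns, the objective equals the subspace distance between $\mathcal R(Y)$ and its projection [11, Appendix B].

An example explains the reservoir. Suppose the columns form $K^{3/2}$ large, equal clusters of near-duplicates. A random support usually contains two columns from one cluster, and $AX$ may be their rescaled difference. A nearly linear number of anchors is likely to miss that cluster. The reservoir contains a representative of it, and only the representatives actually used count toward $s$.

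**Lemma 1.** ASSP satisfies $|\widehat S|\le s$. There are admissible parameters giving (3), and admissible parameters giving (4).

*Proof.* See Appendix A. ∎

## III. Sparse Approximation via ASSP

### A. Definition and Lemmas

**Definition 2.** Given an anchor set $T$ and a reservoir with block family $\mathcal J$, the *cost* of a matrix $Z$ with $m$ rows is
$$\Phi(Z)=\min\Big\{\Big\|P_T^\perp\Big(Z-\sum_{J\in\mathcal J}Z_J\Big)\Big\|+\lambda\sum_{J\in\mathcal J}\|Z_J\|\;:\;\mathcal R(Z_J)\subseteq\mathcal V_{T\cup J}\Big\}.$$

The cost is a seminorm, and $\Phi(Z)=\Phi(P_T^\perp Z)\le\|Z\|$. It cannot increase when $T$ or the reservoir is enlarged. Also, $\Phi(Z)\le\lambda\|Z\|$ if $\mathcal R(Z)\subseteq\mathcal V_{T\cup J}$ for some $J\in\mathcal J$.

The first lemma shows that low cost is sufficient for ASSP. Its proof is the greedy argument of Barron, Cohen, Dahmen, and DeVore [13].

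**Lemma 2.** If $\Phi(Z)^2\le\epsilon\|Z\|^2$, there is a matrix $\widetilde Z$, determined by $Z$, $T$, and $\mathcal J$, such that for every input $Y$,
$$\|Z-\widetilde Z\|^2\le\epsilon\|Z\|^2,\qquad \|Y-A\widehat X\|^2\le\|Y-\widetilde Z\|^2+\epsilon\|Z\|^2. \tag{6}$$

*Proof.* See Appendix B. ∎

The next lemma lets the reservoir stand in for all small subsets of an independent sample.

**Lemma 3.** Fix $T$, take a reservoir of $\rho$ sets, and let $U$ consist of $q$ further draws. With probability at least $1-q^L/\rho$,
$$\Phi(Z)\le(2L+1)\lambda\|Z\|\quad\text{whenever }\mathcal R(Z)\subseteq\mathcal V_{T\cup J},\ J\subseteq U,\ |J|\le L. \tag{7}$$

*Proof.* See Appendix C. ∎

The whitening step is the following.

**Lemma 4.** Assume (7). Let $Q=\sum_aF_aF_a^\top$ be a finite sum in which each $\mathcal R(F_a)$ lies in some $\mathcal V_{T\cup J}$ with $J\subseteq U$ and $|J|\le L$. If $\mathcal R(Z)\subseteq\mathcal R(Q)$, then
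$$\Phi(Z)^2\le(2L+1)^2\lambda^2\,\operatorname{tr}(Q)\operatorname{tr}(Z^\top Q^\dagger Z).$$

*Proof.* Write $Z=\sum_aF_a(F_a^\top Q^\dagger Z)$. By (7), $\Phi(Z)\le(2L+1)\lambda\sum_a\|F_a\|\,\|F_a^\top Q^\dagger Z\|$. Apply the Cauchy–Schwarz inequality, using $\sum_a\|F_a\|^2=\operatorname{tr}Q$ and $\sum_a\|F_a^\top Q^\dagger Z\|^2=\operatorname{tr}(Z^\top Q^\dagger Z)$. ∎

Finally, we need Hoeffding's decomposition [14]. Let $\mu$ be the uniform measure on $\Omega$ and $\mathbf 1_u$ the point mass at $u$. Extend a matrix-valued function $B$ on $\Omega^p$ multilinearly to $p$-tuples of signed measures. We write $B(\xi_I,\mu)$ when coordinate $i$ holds $\xi_i$ for $i\in I$ and $\mu$ otherwise, and similarly for other partitions of the coordinates. For draws $u_1,\dots,u_p$, put $\eta_i=\mathbf 1_{u_i}-\mu$. Then
$$B(u)=\sum_{I\subseteq\{1,\dots,p\}}B(\eta_I,\mu),\qquad\text{and we define}\quad w_I=\mathbb E\|B(\eta_I,\mu)\|^2 .$$

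**Lemma 5.** (i) Let $\xi_i$ be independent centered random signed measures, where $\xi_i$ has $\kappa_i$ times the covariance of $\eta_i$. Then $\mathbb E\|B(\xi_I,\mu)\|^2=w_I\prod_{i\in I}\kappa_i$.

(ii) If $B=\operatorname{Sym}_pC$, where $C$ is a permutation-invariant function of $p_0\le p/b$ draws, then $\sum_Ib^{|I|}w_I\le\mathbb E\|C\|^2$.

*Proof.* See Appendix D. ∎

### B. Performance Guarantee of ASSP

We first bound the cost of a product $BG$, where $B$ has rapidly decaying weights $w_I$ and $G$ may depend on the draws in an arbitrary way. We then split every signal on a random support into $\ell$ such products and a small remainder. In the two propositions, $\Phi$ is formed from $MN$ anchor draws and $\rho$ reservoir sets, all independent of $u$.

**Proposition 1.** Let $p\le N$. Let $B:\Omega^p\to\mathbb R^{m\times m}$ be permutation-invariant, with
$$\mathcal R(B(u))\subseteq\mathcal V_u,\qquad \|B(u)\|\le1,\qquad \sum_Ib^{|I|}w_I\le\omega^2 .$$
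Let $G:\Omega^p\to\mathbb R^{m\times r}$ satisfy $\operatorname{Sym}_p(GG^\top)\preceq I_m$. For a tuple $u$ of $p$ draws,
$$\|\Phi(B(u)G(u))\|_{L^2}\le\frac{(1+\sqrt2)\,\omega}{\sqrt H}+\sqrt{\frac{\delta}{H\theta^\ell}}. \tag{8}$$

*Proof.* Form an array with $p$ rows. Row $i$ contains $u_{i,0}=u_i$, new auxiliary draws $u_{i,1},\dots,u_{i,D}$, and $M$ of the anchor draws, denoted $v_{i,1},\dots,v_{i,M}$. Different rows use different anchor draws. Let $U$ be the set of all $u_{i,d}$, and define
$$\alpha_i=\mathbf 1_{u_{i,0}}-\frac1D\sum_{d=1}^D\mathbf 1_{u_{i,d}},\qquad \nu_i=\frac1M\sum_{d=1}^M\mathbf 1_{v_{i,d}},$$
$$F_I=B(\alpha_I,\nu_{I^c}),\qquad F=\sum_{|I|\le t}F_I .$$
For $|I|\le t$, we have $\mathcal R(F_I)\subseteq\mathcal V_{T\cup J}$, where $J=\{u_{i,d}:i\in I,\ 0\le d\le D\}$ has at most $L$ elements.

Let $\overline F$ be the expectation of $F$ over the auxiliary draws. Neither $G$ nor $\Phi$ depends on these draws. Convexity and Jensen's inequality therefore give
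$$\|\Phi(BG)\|_{L^2}\le\big(\mathbb E\|(B-\overline F)G\|^2\big)^{1/2}+\|\Phi(FG)\|_{L^2}. \tag{9}$$

Permuting the rows preserves the joint law of all draws. It leaves $B(u)$, $F$, $\overline F$, $T$, and $U$ unchanged. If $\Xi\succeq0$ is any function of the draws that is unchanged by row permutations, averaging over these permutations yields
$$\mathbb E\operatorname{tr}(G^\top\Xi G)=\mathbb E\operatorname{tr}\big(\Xi\operatorname{Sym}_p(GG^\top)\big)\le\mathbb E\operatorname{tr}\Xi. \tag{10}$$

**• Second moments of $F_I$.** Put $\zeta_i=\nu_i-\mu$. The centered measures $\alpha_i$ and $\zeta_i$ have $1+1/D$ and $1/M$ times the covariance of $\eta_i$, respectively. Expand
$$F_I=\sum_{I'\supseteq I}B(\alpha_I,\zeta_{I'\setminus I},\mu).$$
Two distinct terms are orthogonal in expectation, because some independent centered measure occurs in exactly one of them. By Lemma 5(i) and (5),
$$\sum_{|I|\le t}\mathbb E\|F_I\|^2\le\sum_{I'}\Big(1+\frac1D+\frac1M\Big)^{|I'|}w_{I'}\le\omega^2. \tag{11}$$

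**• The first term of (9).** Averaging over the auxiliary draws replaces $\alpha_i$ by $\eta_i$. Hence $\overline F$ is the sum of $B(\eta_I,\zeta_{I'\setminus I},\mu)$ over all pairs $I\subseteq I'$ with $|I|\le t$. The matrix $B(u)$ is the sum of the same expression over all pairs with $I=I'$. Distinct pairs again give orthogonal terms, so
$$\begin{aligned}\mathbb E\|B-\overline F\|^2&\le\sum_{|I|>t}w_I+\sum_{I'}\Big(\big(1+\tfrac1M\big)^{|I'|}-1\Big)w_{I'}\\&\overset{(a)}{\le}\Big(b^{-t}+\frac1{(b-1)M}\Big)\omega^2\overset{(b)}{\le}\frac{2\omega^2}H .\end{aligned} \tag{12}$$
Here (a) uses the convexity of $x\mapsto(1+x)^{|I'|}-1$ on $[0,b-1]$, and (b) uses (5). By (10), the same bound holds for $\mathbb E\|(B-\overline F)G\|^2$.

**• The second term of (9).** Let $\mathbb E_\pi$ denote the average over independent permutations of $(u_{i,0},\dots,u_{i,D})$ within each row. Under this average, the $\alpha_i$ are independent and centered, while the $\nu_i$ are fixed. Thus
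$$Q:=\mathbb E_\pi\big[P_T^\perp FF^\top P_T^\perp\big]=\sum_{|I|\le t}\mathbb E_\pi\big[P_T^\perp F_IF_I^\top P_T^\perp\big]. \tag{13}$$
The last expression has the form required in Lemma 4, and $\mathbb E\operatorname{tr}Q\le\omega^2$ by (11). Moreover,
$$\mathcal R(P_T^\perp F)\subseteq\mathcal R(Q)\subseteq P_T^\perp\mathcal V_U .$$
Therefore $\operatorname{rank}Q\le N(D+1)$, however many terms (13) contains.

Let $\mathcal E$ be the event (7). Both $Q$ and $\mathcal E$ are unchanged by row permutations and by the within-row permutations. Put $\Xi_0=F^\top P_T^\perp Q^\dagger P_T^\perp F$. Then
$$\begin{aligned}\mathbb E\big[1_{\mathcal E}\Phi(FG)^2\big]&\overset{(a)}{\le}(2L+1)^2\lambda^2\,\mathbb E\big[\operatorname{tr}(Q)\operatorname{tr}(G^\top\Xi_0G)\big]\\&\overset{(b)}{\le}(2L+1)^2\lambda^2\,\mathbb E\big[\operatorname{tr}(Q)\operatorname{tr}\Xi_0\big]\\&\overset{(c)}{=}(2L+1)^2\lambda^2\,\mathbb E\big[\operatorname{tr}(Q)\operatorname{rank}Q\big]\le\frac{\omega^2}H .\end{aligned} \tag{14}$$
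Step (a) is Lemma 4 for $P_T^\perp FG$. Step (b) is (10) with $\Xi=\operatorname{tr}(Q)\,\Xi_0$. Step (c) holds because the within-row permutations preserve the joint law and $\mathbb E_\pi\operatorname{tr}\Xi_0=\operatorname{tr}(Q^\dagger Q)$.

It remains to treat $\mathcal E^c$. Each $\alpha_i$ has $\ell_1$ norm at most two, so $\|F\|\le\sum_{|I|\le t}2^{|I|}\le(2N+1)^t$. By (10), Lemma 3, and the choice of $\rho$,
$$\mathbb E\big[1_{\mathcal E^c}\Phi(FG)^2\big]\le\mathbb E\big[1_{\mathcal E^c}\|F\|^2\big]\le\frac{(N(D+1))^L(2N+1)^{2t}}{\rho}\le\frac\delta{H\theta^\ell}. \tag{15}$$
Substituting (12), (14), and (15) into (9) proves (8). ∎

Call a $K$-subset $S\subseteq\Omega$ *good* if
$$\mathbb E\,\Phi(Z)^2\le\frac\epsilon2\|Z\|^2$$
for every $Z$ with $\mathcal R(Z)\subseteq\mathcal V_S$, with any number of columns. This property depends only on $A$, $S$, and the parameters.

**Proposition 2.** For every $A$, at least a $1-\delta$ fraction of the $K$-subsets of $\Omega$ is good.

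*Proof.* Suppose not. For each bad $S$, choose $Z_S$ with $\mathcal R(Z_S)\subseteq\mathcal V_S$, $\|Z_S\|=1$, and $\mathbb E\Phi(Z_S)^2>\epsilon/2$. Pad these matrices with zero columns to a common width. This does not change their costs.

**• A signal of large cost.** Take draws $u_1,\dots,u_N$. Since $K\le n/2$, the expected number of draws needed to see $K$ distinct indices is at most $2K$. Thus, with probability at least $1/2$, the first $N_0=4K$ draws contain $K$ distinct indices. Conditioned on this event, the set $S(u)$ of the first $K$ distinct indices is uniform, by symmetry.

Put $Z_0=Z_{S(u)}$ if this event occurs and $S(u)$ is bad. Otherwise put $Z_0=0$. With $\beta=\mathbb E\|Z_0\|^2$, we have
$$\beta>\delta/2,\qquad\|\Phi(Z_0)\|_{L^2}>\sqrt{\epsilon\beta/2}. \tag{16}$$

**• Decomposition of $Z_0$.** We construct $Z_i=Z_i(u_1,\dots,u_{N_i})$, with columns in the span of $a_{u_1},\dots,a_{u_{N_i}}$, such that
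$$\|Z_i\|\le\|Z_0\|,\qquad C_i:=\operatorname{Sym}_{N_i}(Z_iZ_i^\top)\preceq\theta^{-i}I_m. \tag{17}$$
These conditions hold for $i=0$. Given $Z_{i-1}$, let
$$B_i=\operatorname{Sym}_{N_i}(Z_{i-1}Z_{i-1}^\top)=\operatorname{Sym}_{N_i}C_{i-1}.$$
The columns of $B_i$ lie in the span of $a_{u_1},\dots,a_{u_{N_i}}$, and $\|B_i\|\le\operatorname{tr}B_i\le1$. Let $\Pi_i$ be the spectral projection of $B_i$ for its eigenvalues larger than $\theta^{-i}$, and set
$$Z_i=(I_m-\Pi_i)Z_{i-1},\qquad G_i=\theta^{-i/2}B_i^\dagger\Pi_iZ_{i-1}.$$
Both $B_i$ and $\Pi_i$ are invariant under permutations of $u_1,\dots,u_{N_i}$. Hence $C_i=(I_m-\Pi_i)B_i(I_m-\Pi_i)$, which gives (17). For the same reason,
$$\operatorname{Sym}_{N_i}(G_iG_i^\top)=\theta^{-i}B_i^\dagger\Pi_i\preceq I_m.$$
Since $Z_{i-1}-Z_i=\theta^{i/2}B_iG_i$, we obtain
$$Z_0=\sum_{i=1}^\ell\theta^{i/2}B_iG_i+Z_\ell. \tag{18}$$

**• Upper bound on the cost.** By (17),
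$$\mathbb E\|C_{i-1}\|^2\le\theta^{-(i-1)}\mathbb E\operatorname{tr}C_{i-1}\le\theta^{-(i-1)}\beta .$$
By Lemma 5(ii), Proposition 1 applies to $B_i$ and $G_i$ with $\omega^2=\theta^{-(i-1)}\beta$. The matrix $C_\ell$ has rank at most $N$, so
$$\mathbb E\|Z_\ell\|^2=\mathbb E\operatorname{tr}C_\ell\le N\theta^{-\ell}\le\epsilon\delta/72 .$$
Using (18), $H=72\ell^2\theta/\epsilon$, and $\delta<2\beta$, we conclude that
$$\begin{aligned}\|\Phi(Z_0)\|_{L^2}&\le(1+\sqrt2)\,\ell\sqrt{\frac{\theta\beta}H}+\ell\sqrt{\frac\delta H}+\sqrt{\frac{\epsilon\delta}{72}}\\&\le(1+3\sqrt2)\sqrt{\frac{\epsilon\beta}{72}}<\sqrt{\frac{\epsilon\beta}2}.\end{aligned}$$
This contradicts (16). ∎

We can now state the approximation guarantee.

**Theorem 1.** Let $A$ be any real matrix, and run ASSP with admissible parameters. At least a $1-\delta$ fraction of the $K$-subsets is good. If $S$ is good and $\mathcal R(Z)\subseteq\mathcal V_S$, then with probability at least $1-\delta$ over the draws of ASSP, there is a $\widetilde Z$ for which (6) holds for every input $Y$. In particular, each of the following holds with probability at least $1-\delta$.

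(i) If $Y=AX$ and $X$ is supported on $S$, then $\|Y-A\widehat X\|^2\le2\epsilon\|Y\|^2$.

(ii) For any fixed $Y$, $\|Y-A\widehat X\|\le\|P_S^\perp Y\|+2\sqrt\epsilon\,\|Y\|$.

*Proof.* The first assertion is Proposition 2. The anchors and reservoir of ASSP are unions of $g$ independent copies of those used to define goodness. By Markov's inequality, each copy gives $\Phi(Z)^2\le\epsilon\|Z\|^2$ with probability at least $1/2$. By monotonicity, their union does so with probability at least $1-2^{-g}\ge1-\delta$. Now apply Lemma 2. Take $Z=Y$ for (i) and $Z=P_SY$ for (ii). ∎

**Remark 1.** The coefficients may be chosen after seeing $A$ and $S$, and they may be arbitrarily large compared with $\|AX\|$. They must be fixed before the draws of the algorithm.

## IV. Sample Complexity of ASSP Under Measurement Noise

### A. Main Results

Assume that $W$ is independent of the design, the signal, and the draws of ASSP. Assume also that $\mathbb E\exp\langle W,F\rangle\le\exp(\sigma^2\|F\|^2/2)$ for every $F$. By [15, Theorem 2.1], every fixed orthogonal projection $\mathcal P$ of rank at most $d$ on $\mathbb R^{m\times r}$ satisfies
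$$\Pr\big\{\|\mathcal PW\|^2>\sigma^2(2d+3x)\big\}\le e^{-x},\qquad x>0. \tag{19}$$

**Theorem 2.** In model (1), let $A$ be arbitrary and let $X$ be supported on a good set $S$. With probability at least $1-3\delta$,
$$\|A\widehat X-AX\|^2\le6\epsilon\|AX\|^2+38\,\sigma^2s\,(r+\log n). \tag{20}$$

*Proof.* Put $Z=AX$, and condition on draws for which Theorem 1 gives (6). Then $\widetilde E=\widetilde Z-Z$ is fixed and does not depend on $W$. With $E=A\widehat X-Z$, (6) reads
$$\|W-E\|^2\le\|W-\widetilde E\|^2+\epsilon\|Z\|^2 .$$
Let $z$ be the norm of the projection of $W$ onto the multiples of $\widetilde E$. Since $\mathcal R(E)\subseteq\mathcal V_{\widehat S\cup S}$,
$$2\langle W,E\rangle\le\tfrac12\|E\|^2+2\|P_{\widehat S\cup S}W\|^2,\qquad 2|\langle W,\widetilde E\rangle|\le\|\widetilde E\|^2+z^2 .$$
Expanding the squares and using $\|\widetilde E\|^2\le\epsilon\|Z\|^2$ gives
$$\|E\|^2\le6\epsilon\|Z\|^2+4\|P_{\widehat S\cup S}W\|^2+2z^2 .$$
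Note that $s\ge\max\{K,\log(1/\delta)\}$. The set $\widehat S\cup S$ has at most $2s$ elements, so it takes at most $n^{2s}$ values. By (19) and a union bound, with probability at least $1-2\delta$,
$$\|P_{\widehat S\cup S}W\|^2\le\sigma^2(4sr+6s\log n+3s),\qquad z^2\le5\sigma^2s .$$
These bounds imply (20). ∎

For $r=1$ and $\|AX\|^2\le m$, the error per sample is therefore at most $44\epsilon$ once $m\ge\sigma^2s(1+\log n)/\epsilon$. By (3) and (4), it is enough to take
$$m=O_\gamma\Big(\frac{\sigma^2K\Lambda^\gamma\log n}{\epsilon^2}\Big)\qquad\text{or}\qquad m=O\Big(\frac{\sigma^2K\log^{16}\Lambda\,\log n}{\epsilon^2}\Big). \tag{21}$$

The next theorem treats the Gaussian model used in [6]–[8]. Part (ii) is a standard lower bound, included to show that it holds for random supports.

**Theorem 3.** Let $r=1$, and let the rows of $A$ be independent $\mathcal N(0,\Sigma)$ vectors, where $\Sigma\succeq0$ is arbitrary and unknown. Let $S$ be a uniform $K$-subset independent of $A$. Let $x=x(S)$ be supported on $S$, with $x^\top\Sigma x\le1$.

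(i) If $m\ge c(1+\sigma^2/\epsilon)\,s\log n$, then with probability at least $1-5\delta$, ASSP satisfies
$$(\widehat x-x)^\top\Sigma(\widehat x-x)\le100\epsilon .$$

(ii) Suppose $\Sigma=I_n$, the noise is standard Gaussian, and $x_j=K^{-1/2}$ for $j\in S$. Any estimator with $\|\widehat x-x\|^2\le1/32$ with probability at least $1/2$ requires $m\ge\frac K3\log\frac nK-2$.

*Proof.* See Appendix E. ∎

### B. Connection With Earlier Work

Table I compares the sample bounds. Relative to (2), setting (i) lowers the exponent of $K$ from four to $1+\gamma$, lowers the exponent of $1/\delta$ from one to $\gamma$, and removes $\kappa$. It pays an extra factor $\epsilon^{-\gamma}$. Setting (ii) runs in polynomial time when $\Lambda\le\exp((\log n)^{1/7})$. For polylogarithmic $K$ and constant $\sigma,\epsilon,\delta$, it is optimal up to a power of $\log\log n$.

**Table I. Sample bounds for constant $\sigma$, $\epsilon$, and $\delta$**

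| Method | Design | Support | Samples | Time |
|---|---|---|---|---|
| Best subset [1] | any | any | $K\log(n/K)$ | $n^{O(K)}$ |
| Rescaled Lasso [7] | rescalable Gaussian | any | $K^2\log n$ | polynomial in $n$ and a logarithmic scaling parameter |
| Preconditioning [10] | any | random | $(K^4+K^2\log n)(\log\log\kappa)^2$ | $\operatorname{poly}(m,n,\log\kappa)$ |
| ASSP (i) | any | random | $K^{1+\gamma}\log n$ | $mn\operatorname{poly}(K)$ |
| ASSP (ii) | any | random | $K\log^{16}(2K)\log n$ | $mn\exp(O(\log^72K))$ |

Theorem 1 also bears on greedy subset selection. The guarantees in [4], [5] deteriorate with a submodularity ratio or a smallest singular value. For worst-case supports, Lin, Mirrokni, and Woodruff [16] show under a small-set expansion hypothesis that a nearly linear dependence of the output sparsity on the restricted condition number is necessary. On most supports, Theorem 1 has no such dependence.

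Besides [11]–[14], several ideas have earlier sources.

- Enlarging the dictionary to obtain small $\ell_1$ representations is the feature adaptation approach of [6].
- Splitting the signal into a known small set of columns and an $\ell_1$-bounded remainder is due to [10]. So is the observation that ill-conditioned random submatrices force columns to lie near the span of other random columns.
- The exchangeability argument in Lemma 3 is of the kind used for uniform row sampling in [17].
- The truncations in Proposition 2 are modeled on Cuculescu's projections [18].
- Extracting small witnesses from low-degree structure follows the spirit of the Friedgut–Bourgain theory of coarse thresholds [19].

## V. Conclusion and Discussion

On random supports and at constant accuracy, sparse regression has no polynomial computational gap in the sparsity, whatever the design. The proof uses only one property of $A$: any $N$ columns span at most $N$ dimensions. This fact bounds the remainder in (18), and after whitening it bounds the cost in (14).

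The result has three limitations. The bounds (21) scale with accuracy essentially as $\epsilon^{-2}$, like (2), whereas exhaustive search attains $\epsilon^{-1}$. We do not remove the factors $K^\gamma$ and $(\log K)^{O(1)}$. Finally, the running time has a large exponent in $\Lambda$, so ASSP as specified is a theoretical algorithm.

## Appendix A: Proof of Lemma 1

Each block has at most $L^2+1$ indices, so $|\widehat S|\le s$. Each iteration examines at most $n(g\rho)^L$ blocks, at $O(ms(s+r))$ operations per block. Note that $\Lambda\ge4$.

*Setting (i).* Take
$$\ell=\lceil4/\gamma\rceil,\qquad b=\lceil(288\Lambda)^{1/\ell^2}\rceil+2,\qquad N_i=4Kb^i,$$
$$\theta=b^{\ell+1},\qquad D=1,\qquad M=\lceil H\rceil,\qquad t=(\ell+1)^2 .$$
Since $b\ge3$, the first and third conditions in (5) hold. The others follow from
$$b^t=b^{\ell^2}b^\ell\theta\ge288\Lambda\,\ell^2\theta\ge H,\qquad \theta^\ell\ge288\Lambda b^\ell=\frac{72N}{\epsilon\delta}.$$
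Here $L$ depends only on $\gamma$, so $s=O_\gamma(g\,b^{2\ell+1}K/\epsilon)$. Also, $b^{2\ell+1}=O_\gamma(\Lambda^{3/\ell})$, $g=O_\gamma(\Lambda^{1/\ell})$, and $\rho\le\Lambda^{O_\gamma(1)}$. This gives (3).

*Setting (ii).* Let $\ell$ be the least positive integer with $2^\ell\ge216(4K+\ell)/(\epsilon\delta)$. Then $\ell=\Theta(\log\Lambda)$. Take
$$\theta=2,\quad b=1+\frac1\ell,\quad N_i=\lceil bN_{i-1}\rceil,\quad D=2\ell,\quad M=\ell\lceil H\rceil,\quad t=\ell\lceil\log_2H\rceil .$$
Since $N_i+\ell\le b(N_{i-1}+\ell)$, we have $N\le3(4K+\ell)$. Together with $b^\ell\ge2$, this verifies (5). Moreover,
$$L=O(\ell^3),\quad k_{\max}=O(K\ell^{10}/\epsilon),\quad s=O(K\ell^{16}/\epsilon),\quad\log(g\rho)=O(\ell^4).$$
Thus $(g\rho)^L=\exp(O(\ell^7))$, which gives (4). ∎

## Appendix B: Proof of Lemma 2

Take a minimizer $(Z_J)$ in Definition 2, and put
$$\widetilde Z=\sum_JZ_J+P_T\Big(Z-\sum_JZ_J\Big),\qquad h=\sum_J\|Z_J\| .$$
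Then $\|Z-\widetilde Z\|\le\sqrt\epsilon\|Z\|$ and $h\le\sqrt\epsilon\|Z\|/\lambda$.

Let $R^k=P_{S^k}^\perp Y$ and $\Delta_k=\|R^k\|^2-\|Y-\widetilde Z\|^2$. For each $J\in\mathcal J$, the selection rule gives
$$\|P_{S^k\cup J}R^k\|^2=\|R^k\|^2-\|P^\perp_{S^k\cup J}Y\|^2\le\Delta_k-\Delta_{k+1}.$$
The columns of $R^k$ are orthogonal to $\mathcal V_T$. Therefore
$$\begin{aligned}\|R^k\|^2&=\langle R^k,Y-\widetilde Z\rangle+\sum_J\langle R^k,Z_J\rangle\\&\le\tfrac12\big(\|R^k\|^2+\|Y-\widetilde Z\|^2\big)+h\sqrt{\Delta_k-\Delta_{k+1}} .\end{aligned}$$
That is, $\Delta_k\le2h\sqrt{\Delta_k-\Delta_{k+1}}$.

If $\Delta_{k_{\max}}\le0$, we are done. Otherwise every $\Delta_k$ is positive, $h>0$, and
$$\frac1{\Delta_{k+1}}-\frac1{\Delta_k}\ge\frac{\Delta_k-\Delta_{k+1}}{\Delta_k^2}\ge\frac1{4h^2}.$$
Summing gives $\Delta_{k_{\max}}\le4h^2/k_{\max}\le\epsilon\|Z\|^2$. ∎

## Appendix C: Proof of Lemma 3

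Write the $q$ draws as $u_1,\dots,u_q$. Fix a position $i$ and a set $I$ of at most $L-1$ other positions. Extend $u_I$ by new draws to a collection $\Gamma_0$ of $L$ draws. Given $u_i$, the set $\Gamma_0$ and the $\rho$ reservoir sets are independent and identically distributed. Hence $\Gamma_0$ is the unique minimizer of $\|P_{T\cup\Gamma}^\perp a_{u_i}\|$ among these $\rho+1$ sets with probability at most $1/(\rho+1)$. Outside this event, some reservoir set $\Gamma$ satisfies
$$\|P_{T\cup\Gamma}^\perp a_{u_i}\|\le\|P^\perp_{T\cup\Gamma_0}a_{u_i}\|\le\|P^\perp_{T\cup u_I}a_{u_i}\|.$$

There are at most $q^L$ pairs $(i,I)$. Thus the following holds with probability at least $1-q^L/\rho$. For every $J\subseteq U$ with $|J|\le L$ and every $j\in J$, there is a reservoir set $\Gamma(j)$, which may depend on $J$, such that
$$\|P^\perp_{T\cup\Gamma(j)}a_j\|\le d_j:=\|P^\perp_{T\cup(J\setminus\{j\})}a_j\| .$$

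Assume this event, and write $Z=Z_T+\sum_{j\in J}a_jx^j$, where $\mathcal R(Z_T)\subseteq\mathcal V_T$ and the $x^j$ are row vectors. Applying $P^\perp_{T\cup(J\setminus\{j\})}$ gives $d_j\|x^j\|\le\|Z\|$. Hence
$$Z^{(j)}=P^\perp_{T\cup\Gamma(j)}a_jx^j$$
has norm at most $\|Z\|$, and its columns lie in $\mathcal V_{T\cup\Gamma(j)\cup\{j\}}$. The remainder $Z-\sum_jZ^{(j)}$ has norm at most $(L+1)\|Z\|$. Its columns are spanned by those indexed by $T$ and the at most $L$ sets $\Gamma(j)$.

Each piece therefore lies in $\mathcal V_{T\cup J'}$ for some $J'\in\mathcal J$. Their norms sum to at most $(2L+1)\|Z\|$, which proves (7). ∎

## Appendix D: Proof of Lemma 5

(i) The squared norm is a fixed linear combination of monomials $\prod_{i\in I}\xi_i(j_i)\xi_i(j_i')$. By independence, the expectation of each monomial is $\prod_{i\in I}\kappa_i$ times its expectation for the $\eta_i$.

(ii) Let $C^{(d)}$ be the Hoeffding component of $C$ on $d$ specified coordinates. By orthogonality,
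$$\mathbb E\|C\|^2=\sum_d\binom{p_0}d\mathbb E\|C^{(d)}\|^2 .$$
The function $B$ is the average of $C$ over all $p_0$-subsets of the $p$ positions. A fixed $d$-set $I$ is contained in a fraction
$$f_d=\binom{p_0}d\Big/\binom pd\le(p_0/p)^d\le b^{-d}$$
of these subsets. The other subsets contribute nothing to the $I$-component. Hence $B(\eta_I,\mu)=f_dC^{(d)}(u_I)$, and
$$\sum_{|I|=d}w_I=f_d\binom{p_0}d\mathbb E\|C^{(d)}\|^2 .$$
Multiply by $b^d$ and sum over $d$. ∎

## Appendix E: Proof of Theorem 3

(i) For $d\le m$, all singular values of an $m\times d$ standard Gaussian matrix lie within $\sqrt d+y$ of $\sqrt m$, except with probability $2e^{-y^2/2}$ [20, Theorem II.13]. Write $A$ as a standard Gaussian matrix times $\Sigma^{1/2}$. Apply this bound on the images under $\Sigma^{1/2}$ of the at most $n^{2s}$ coordinate subspaces of dimension at most $2s$. Since $\log(1/\delta)\le s$, for $c$ large enough we obtain, with probability at least $1-\delta$,
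$$\tfrac14v^\top\Sigma v\le\tfrac1m\|Av\|^2\le4\,v^\top\Sigma v\qquad\text{for all $2s$-sparse }v .$$
Given $A$, the support $S$ is good with probability at least $1-\delta$. Both $x$ and $\widehat x-x$ are $2s$-sparse. Theorem 2 therefore gives, with overall probability at least $1-5\delta$,
$$(\widehat x-x)^\top\Sigma(\widehat x-x)\le96\epsilon+\frac{152\,\sigma^2s(1+\log n)}m\le100\epsilon .$$

(ii) Each observation has variance two, so the mutual information between $S$ and $(A,Y)$ is at most $\frac m2\log2$. If $\|\widehat x-x\|^2\le1/32$, then thresholding $\widehat x$ at $1/(2\sqrt K)$ gives a set that differs from $S$ in at most $K/8$ indices. At most $(8en/K)^{K/8}$ supports are that close to a given set, whereas $\binom nK\ge(n/K)^K$. Fano's inequality for approximate recovery gives
$$\Big(\frac m2+1\Big)\log2\ge\frac12\Big(K\log\frac nK-\frac K8\log\frac{8en}K\Big)\ge0.15\,K\log\frac nK,$$
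where the last step uses $n\ge2K$. This proves the claim. ∎
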